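\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\title{The Burago--Zalgaller Embedding Theorem\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\startproof{\medskip\noindent{\bf Proof: }}
\def\finishproof{\hfill$\square$\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\id{\mathrm{id}}
\def\nn{\mathbf{n}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
An origami hypersurface is a piecewise affine isometric embedding of a closed polyhedral $n$-manifold into $\R^{n+1}$. We prove that a closed polyhedral $n$-manifold, with an arbitrary metric, is realized as an origami hypersurface whenever it has a locally flat piecewise linear embedding into $\R^{n+1}$. The case $n=2$ is due to Burago and Zalgaller.
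\end{abstract}

\section{Introduction}

\subsection{The Main Result}

A {\it polyhedral $n$-manifold\/} is a closed PL manifold $M$ glued from finitely many Euclidean $n$-simplices by isometries of their faces. We assume $n\ge2$ and put no condition on the cone angles. An {\it origami map\/} is a continuous map which is an affine isometry on each simplex of some finite subdivision. An {\it origami hypersurface\/} is an injective origami map $M\to\R^{n+1}$.

A {\it smooth triangulation\/} of a smooth manifold $B$ is a homeomorphism $\gamma:M\to B$ which is smooth on each closed simplex of some subdivision, and whose piecewise linear derivative at each point is injective [{\bf Mu}].

\begin{theorem}[Realization]
Let $M$ be a polyhedral $n$-manifold which smoothly triangulates a smooth closed hypersurface $B\subset\R^{n+1}$. Then $M$ is realized as an origami hypersurface. The image is a normal graph over a scaled copy of $B$.
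\end{theorem}

The hypothesis does not involve the metric. Hirsch [{\bf H}] proved that a closed locally flat PL hypersurface in $\R^{n+1}$ smoothly triangulates some smooth hypersurface in $\R^{n+1}$. This gives the following form of the result.

\begin{corollary}
A polyhedral $n$-manifold with a locally flat PL embedding into $\R^{n+1}$ has an isometric PL embedding into $\R^{n+1}$. In particular, every polyhedral metric on the standard PL $n$-sphere is realized in $\R^{n+1}$.
\end{corollary}

The dimension $n+1$ is optimal, since no closed $n$-manifold embeds into $\R^n$.

\subsection{History and Context}

Earlier work treats surfaces, or gives up injectivity, or uses many extra dimensions.

\medskip\noindent $\bullet$ In 1954--55, J. Nash [{\bf N}] and N. Kuiper [{\bf Ku}] construct $C^1$ isometric embeddings of Riemannian manifolds. Kuiper's work covers codimension one.

\medskip\noindent $\bullet$ In 1958, V. Zalgaller [{\bf Z}] constructs non-injective origami maps from $n$-dimensional polyhedra to $\R^n$, for small $n$. M. Gromov [{\bf G}] asks about general $n$, and S. Krat [{\bf Kr}] and A. Akopyan [{\bf A}] answer him.

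\medskip\noindent $\bullet$ In 1960 and 1995, Y. Burago and V. Zalgaller [{\bf BZ1}], [{\bf BZ2}] embed every orientable polyhedral surface isometrically into $\R^3$. Their proof uses acute triangulations and almost conformal maps. See [{\bf LT}] for an account.

\medskip\noindent $\bullet$ In 1981, U. Brehm [{\bf Br}] extends any distance non-increasing map of a finite set to a piecewise isometry of Euclidean space. We use his basic move.

\medskip\noindent $\bullet$ In 2012, E. Saucan [{\bf Sa}] studies whether the Burago--Zalgaller proof extends to dimensions $n\ge3$, and concludes that it has no direct extension.

\medskip\noindent $\bullet$ In 2012, B. Minemyer [{\bf Mi}] proves that every $n$-dimensional polyhedron has an isometric PL embedding into $\R^{3n}$. This is the best published bound we know for general polyhedral $n$-manifolds with $n\ge3$.

\medskip\noindent $\bullet$ In 2026, P. Doyle, F. Lander, R. Schwartz and S. Trettel [{\bf DLST}], building on [{\bf DS}] and [{\bf L}], realize every flat $2$-torus with $8$ vertices. They flatten the torus into the plane, lift it vertically, and correct it horizontally.

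\subsection{Proof Strategy and Organization}

We start from the key observation of [{\bf DLST}]. An embedded vertical lift stays embedded when its heights are crushed by any amount and its points are moved a little horizontally. Horizontal motions are therefore available for repairing the metric.

In [{\bf DLST}] the repair comes from the implicit function theorem. In higher dimensions there is one equation for each face of codimension two, and the system is typically overdetermined. So we crush the ambient space instead, by folding it along nearly horizontal mirrors. Such a folding preserves lengths exactly, and it takes graphs of bounded slope to graphs, however singular they are. In \S\ref{sec:fold} we produce these foldings. The rest of the proof has three steps.

\medskip\noindent{\bf Step 1:} We flatten $M$ onto a small copy of $B$, and we flatten the normal cone of each simplex into a horizontal space. These maps shorten lengths and fit together as products. See \S\ref{sec:flat}.

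\medskip\noindent{\bf Step 2:} We lift the flattened maps to nearly isometric graphs, keeping the product structure and a bound on the slope. See \S\ref{sec:lift}.

\medskip\noindent{\bf Step 3:} We correct the lifts by foldings, using induction on the codimension of a simplex. See \S\ref{sec:real}.

\section{Producing Foldings}
\label{sec:fold}

\subsection{Crushing One Direction}

Let $U$ be a flat $d$-manifold. A {\it folding\/} is a continuous map $\Psi:U\to\R^d$ which is an isometry on each cell of a locally finite decomposition into convex polytopes. We call the cells {\it pieces}.

Let $f:U\to\R^d$ be a $C^1$ map, and write $L=df$. Let $\xi$ be a continuous unit vector field and let $t>0$ be small. We call $f$ {\it thin along $\xi$}, with constant $C$, if its defect $\Theta(v)=|v|^2-|Lv|^2$ satisfies
\begin{equation}
\label{thin}
C^{-1}\bigl(\ip{v}{\xi}^2+t|v|^2\bigr)\le\Theta(v)\le C\bigl(\ip{v}{\xi}^2+t|v|^2\bigr).
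\end{equation}
So $f$ contracts $\xi$ by a definite amount and is almost isometric on $\xi^\perp$. Let $\xi'$ be a unit normal to $L(\xi^\perp)$. We put the norms
\[
|v|_\Theta=\Theta(v)^{1/2},\qquad |\eta|_*=\ip{(I-LL^T)^{-1}\eta}{\eta}^{1/2}
\]
on the source and target. By (\ref{thin}), $\Theta$ has $d-1$ eigenvalues comparable to $t$ and one comparable to $1$. The singular directions of $L$ belonging to the last one are within $O(\sqrt t)$ of $\xi$ and $\xi'$. Hence, with constants independent of $t$,
\begin{equation}
\label{norms}
|v|_\Theta\asymp|\ip{v}{\xi}|+\sqrt t\,|v|,\qquad
|\eta|_*\asymp|\ip{\eta}{\xi'}|+\frac{|\eta-\ip{\eta}{\xi'}\xi'|}{\sqrt t}.
\end{equation}

A folding $\Psi$ {\it follows $f$ at scale $a$}, with constant $A$, if
\begin{enumerate}
\item[(F1)] $|\Psi-f|_*\le Aa$;
\item[(F2)] $|d\Psi(v)-df(v)|_*\le A|v|_\Theta$ on every piece;
\item[(F3)] every $\Theta$-ball of radius $a$ meets at most $A$ pieces.
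\end{enumerate}
By (F2), $d\Psi$ is within $O(\sqrt t)$ of $df$ on $\xi^\perp$. Since $d\Psi$ is an isometry, it sends $\xi$ to within $O(\sqrt t)$ of $\pm\xi'$. In this sense the mirrors of $\Psi$ are nearly perpendicular to $\xi$.

\begin{lemma}
\label{compose}
Let $f_1$ be thin along $\xi_1$, and let $f_2$ be thin along $\xi_2$. Suppose that $f=f_2\circ(\id\times f_1)$ is defined, where $\id$ is the identity of a Euclidean factor, and that $\xi_2$ is within $\sqrt t$ of $\xi_1'$ at corresponding points. Then $f$ is thin along $\xi_1$. If $\Psi_i$ follows $f_i$ at a sufficiently small scale $a$, then $\Psi_2\circ(\id\times\Psi_1)$ follows $f$ on any given compact set. The new constants depend only on the old ones.
\end{lemma}

\startproof
Let $L_1,A_1$ be the derivatives of $\id\times f_1$ and $\id\times\Psi_1$, and let $L_2,A_2$ be those of $f_2$ and $\Psi_2$. The defect of $f$ is $\Theta_1(v)+\Theta_2(L_1v)$, and
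\[
\ip{L_1v}{\xi_2}=O\bigl(|\ip{v}{\xi_1}|+\sqrt t\,|v|\bigr).
\]
This gives (\ref{thin}), with $\Theta_2$ supplying the lower bound on the Euclidean factor.

Use the expressions in (\ref{norms}) as norms on all three spaces. Then $|\cdot|_\Theta\le O(1)|\cdot|_*$, and $L_1$ is bounded for the $\Theta$-norms. By (F2), so is $A_1$. For unit $v\perp\xi_2$ we have $\ip{L_2\xi_2}{L_2v}=-\Theta_2(\xi_2,v)=O(\sqrt t)$. So $L_2$ is bounded for the $*$-norms. Now (F2) follows from
\[
A_2A_1-L_2L_1=(A_2-L_2)A_1+L_2(A_1-L_1),
\]
and (F1) follows in the same way, with an error $o(a)$ from linearizing $f_2$. Finally, $\id\times\Psi_1$ maps a ball of radius $a$ into a ball of radius $O(a)$. This gives (F3).
\finishproof

\subsection{Pulling}

We recall Brehm's move [{\bf Br}], [{\bf PY}]. Let $\Psi$ be a folding of a convex domain, let $p$ be a point of the domain, and let $b\in\R^d$. Since $\Psi$ is $1$-Lipschitz, the set
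\[
\Omega=\{X:\ |\Psi(X)-b|>|X-p|\}
\]
is star-shaped about $p$. Assume it is relatively compact. On a piece where $\Psi$ is an isometry $J$ with $J(p)\ne b$, the boundary of $\Omega$ lies in the bisector of $p$ and $J^{-1}(b)$. On the cone from $p$ over this part of the boundary, replace $\Psi$ by the reflection in the bisector followed by $J$. The result is a folding which sends $p$ to $b$ and equals $\Psi$ outside $\Omega$. We say that we have {\it pulled\/} $\Psi$ to $(p,b)$. Pulling at most doubles the number of pieces.

Put the form $Q(X,Y)=|X|^2-|Y|^2$ on $\R^d\times\R^d$. Graphs of isometries are exactly the affine $d$-planes on whose directions $Q$ vanishes. We call them {\it null planes}. Pulling to a point $s$ replaces a null plane $P\not\ni s$ by the affine span of $s$ and $\{s'\in P:Q(s'-s)=0\}$. If $s\in P$ we leave $P$ alone. This operation commutes with the group $\cal G$ of affine isometries of $Q$.

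Let $\Lambda$ be a diagonal matrix with entries in $[0,1]$. A null plane is {\it $\kappa$-regular\/} for $\Lambda$ if its direction vectors $(u,u')$ satisfy $|u+\Lambda u'|\ge\kappa|u'|$. It is {\it regular\/} if this holds for some $\kappa>0$.

\begin{lemma}
\label{generic}
Fix numbers $\kappa,\delta,K>0$, a finite sequence of points $s_i$, finitely many null planes $\Pi_i$, and a neighborhood of the identity in $\cal G$. There is $\kappa'>0$ with the following property.

Let $\Lambda$ have an entry at most $1-\delta$. Suppose we are given at most $K$ null planes which are $\kappa$-regular and pass within $K$ of the origin. Then the neighborhood contains an element $g$ for which the following planes are $\kappa'$-regular: the planes $g\Pi_i$, and all planes obtained from a given one by pulling successively to a subsequence of the points $gs_i$.
\end{lemma}

\startproof
The form $Q$ is negative semidefinite on $\{u+\Lambda u'=0\}$. The null vectors there form an isotropic subspace $Z$, whose dimension $j<d$ is the number of entries of $\Lambda$ equal to $1$. A null plane is regular exactly when its direction space meets $Z$ trivially. We then say that it {\it avoids\/} $Z$.

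An isotropic $j$-space is the graph of an isometric embedding of a $j$-dimensional subspace of $\R^d$ into $\R^d$. Since $j<d$, these graphs form a connected manifold. Those avoided by a fixed null plane form the complement of a proper algebraic subset, so they are dense.

Fix a subsequence of the $s_i$, and let $T$ be the corresponding self-map of the space of null planes. It is semialgebraic, and hence continuous on a dense open set. The pairs $(P',Z')$ with $P'$ in this set and $T(P')$ avoiding $Z'$ form a dense open set $\cal O$.

Suppose that $P$ avoids $Z$. The direction space of $P$ is its own $Q$-orthogonal complement, so its pairing with $Z$ has rank $j$. By Witt's extension theorem, $\cal G$ is transitive on the open set of all such pairs. Thus $g\mapsto(g^{-1}P,g^{-1}Z)$ is an open map, and the preimage of $\cal O$ is open and dense in $\cal G$. For $g$ in this preimage, the pulled plane $gT(g^{-1}P)$ is regular and depends continuously on $P$. The planes $g\Pi_i$ are also regular for a dense open set of $g$.

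Choose $g$ in the finitely many dense open sets that arise. It works, with a common positive $\kappa'$, for all nearby choices of $\Lambda$ and of the given planes. These choices range over a compact set, so one $\kappa'$ suffices.
\finishproof

\subsection{Extending a Folding}

\begin{proposition}
\label{engine}
Given $d,C,A$ there is $A'$ with the following property. Let $f:U\to\R^d$ be thin with constant $C$. Let $U_0\subset U$ be open, possibly empty, and let $S_0\subset U_0$ and $S\subset U$ be compact. Suppose that $a$ is sufficiently small and that $\Psi_0$ is a folding of $U_0$ which follows $f$ at scale $a$ with constant $A$. Then there is a folding near $S\cup S_0$ which equals $\Psi_0$ near $S_0$ and follows $f$ at scale $a$ with constant $A'$.
\end{proposition}

The point is that $A'$ does not depend on $t$ or on $f$. Only the threshold for $a$ does.

\startproof
We may assume $A\ge2d$. We measure distances with $\Theta$. Let $K$ be a large constant. We first show how to add one ball of radius $3Ka$ to the domain.

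Take the center of the ball and its image under $f$ as origins. Choose orthonormal coordinates $X,Y$ in which $df$ at the center is a nonnegative diagonal matrix $\Lambda$. Define $u,u'$ by
\[
X=a(I-\Lambda^2)^{-1/2}(u+\Lambda u'),\qquad Y=a(I-\Lambda^2)^{-1/2}(\Lambda u+u').
\]
Then
\[
Q(X,Y)=a^2Q(u,u'),\qquad |X|_\Theta=a|u+\Lambda u'|,\qquad |Y-\Lambda X|_*=a|u'|.
\]
Up to errors which vanish with $a$, (F1) says that $|u'|\le A$ on the graph of the folding, and (F2) says that its planes are $1/A$-regular. One entry of $\Lambda$ is bounded away from $1$ in terms of $C$.

Consider the graph $u'_i=\operatorname{dist}(u_i,2\Z)$, which is made of cubes lying in null planes. Any two of its points satisfy $Q(s-s')\ge0$. Apply an element $g\in\cal G$ close to the identity. The inequality persists, so the projection of the graph to the $X$-space is injective. By degree, the projection covers the ball of radius $5Ka$. So over this ball we have the graph of a folding, which we call the {\it pattern}. It satisfies (F1).

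Pull the existing folding, in turn, to each vertex of the pattern which lies within $4Ka$ of the center and at least $10Aa$ inside the existing domain. To see that this is allowed, note that
\[
Q(X,\Lambda X+\eta)\ge|X|_\Theta^2-2|X|_\Theta|\eta|_*-|\eta|_*^2 .
\]
By (F1), each set $\Omega$ therefore lies within $6Aa$ of its vertex. The new graph consists of segments from that vertex to the old graph, so (F1) persists. A later pull does not move an earlier vertex, because $Q(s-s')\ge0$.

A $1$-Lipschitz map which agrees with an isometry on the vertices of a polytope agrees with it on the polytope. So the pulled folding equals the pattern at all points of the $3Ka$-ball which are at least $20Aa$ inside the old domain. Shrink the old domain by $20Aa$, and extend by the pattern over the $3Ka$-ball. The number of pulls is bounded, so (F3) holds with a new constant. By Lemma~\ref{generic} we can choose $g$ so that (F2) holds with a new constant.

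Now let $S_1\subset U_0$ be a compact neighborhood of $S_0$. Take a maximal $Ka$-separated subset of $S\setminus S_1$. Color it so that points of one color are at least $20Ka$ apart. For small $a$ the number $J$ of colors needed depends only on $d$. Add the balls about these points, one color at a time. The total shrinkage is at most $21JAa$, which is less than $Ka$ if we take $K=100JA$. So the final domain contains $S\cup S_1$. Nothing changes near $S_0$, and the constants have deteriorated only $J$ times.
\finishproof

\section{The Flattened Manifold}
\label{sec:flat}

\subsection{Levels and Cores}

Subdivide $M$ so that $\gamma$ is smooth on each simplex. Near the interior of a simplex $\tau$ of codimension $m$, the manifold $M$ is locally isometric to $\tau\times C_\tau$. Here $C_\tau$ is the $m$-dimensional {\it normal cone}. We write points as $(x,y)$, and $\partial_r$ denotes the unit radial field on $C_\tau$. We write $\sigma<\tau$ if $\sigma$ is a proper face of $\tau$. In this case $\tau$ determines a face of $C_\sigma$, which we also call $\tau$, and its normal cone is again $C_\tau$.

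We will choose a constant $c>0$ and radii $r_0\gg r_1\gg\cdots\gg r_{n-1}$. When we discuss a simplex $\tau$ we write $r=r_\tau=r_{\dim\tau}$ and $w=cr/50$. For $\dim\tau\le n-2$, the {\it hole}, {\it collar\/} and {\it shell\/} of $\tau$ are the sets
\[
|y|<r-w,\qquad r-w\le|y|\le r+5w,\qquad r-w\le|y|\le2r .
\]
We always remove from these sets the holes of the faces of $\tau$. Then two shells meet only if one simplex is a face of the other.

We work at several {\it levels\/} at once. For each $\sigma$ of codimension $m\ge2$, level $\sigma$ concerns maps from the shell in $C_\sigma$ to $\R^m\times\R$. The {\it vertical\/} vector $e$ is the last basis vector. Level $\emptyset$ concerns maps from $M$ to $\R^{n+1}$, and there $e$ at a point $p$ is the outward unit normal to $B$ at $\gamma(p)$. {\it Horizontal\/} means perpendicular to $e$.

At level $\sigma$, each simplex $\tau>\sigma$ of dimension at most $n-2$ has a {\it core}, namely its part outside the holes of its faces. We denote the core by $\tau$ as well. The complement of all the holes is a flat manifold, the {\it bulk}. We count it as one more core, above all the others, whose normal cone is a point.

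All our constructions depend on a small number $\epsilon$. We write $\approx$ for equality up to an error which tends uniformly to $0$ with $\epsilon$, and $o(r)$ for $r$ times such an error. Constants named $c$ or $\kappa$ do not depend on $\epsilon$. We make each construction on a slightly larger set than stated, so that we can shrink domains finitely many times without comment.

\subsection{The Flattening}

For a simplex $\tau$ of codimension $m\ge1$, fix an orthonormal trivialization of the normal bundle of $\gamma(\tau)$ in $B$. For $\zeta$ in the closed simplex $\tau$, take the derivative of $\gamma$ at $\zeta$ modulo the directions tangent to $\tau$. This is a homogeneous piecewise linear homeomorphism
\[
P^\tau_\zeta:C_\tau\to\R^m,
\]
and it depends smoothly on $\zeta$. Let $b_\tau$ be the barycenter of $\tau$, and put $\omega_\tau=P^\tau_{b_\tau}/|P^\tau_{b_\tau}|$. We use $\gamma$ and these maps to orient everything.

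\begin{lemma}
\label{flatten}
There are $c,\kappa>0$ such that the following holds for every $\epsilon$. At each level $\sigma$ there is a map $h_\sigma$, smooth on each core. Along each core $\tau$ of codimension $m$ there is a smooth field $N^\sigma_\tau$ of linear isometric embeddings of $\R^m$, normal to $h_\sigma(\tau)$. For $\sigma\ne\emptyset$, both have horizontal values. Moreover:
\begin{enumerate}
\item[\rm(H1)] $(dh_\sigma,N^\sigma_\tau)$ is $\approx$ a horizontal, orientation-preserving linear map with singular values in $[\kappa,1]$.
\item[\rm(H2)] If $\sigma<\tau<\rho$, then on the part of the core $\rho$ in the shell of $\tau$,
\begin{gather*}
h_\sigma(x,y)=h_\sigma(x)+N^\sigma_\tau h_\tau(y)+o(r_\tau),\\
dh_\sigma\approx(dh_\sigma|_\tau,\ N^\sigma_\tau dh_\tau),\qquad N^\sigma_\rho\approx N^\sigma_\tau N^\tau_\rho .
\end{gather*}
\item[\rm(H3)] $h_\emptyset\approx c\gamma$. On the collar of $\sigma\ne\emptyset$,
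\[
h_\sigma(y)=(cr+|y|-r)\,\omega_\sigma(y)+o(r),\qquad dh_\sigma(\partial_r)\approx\omega_\sigma(y).
\]
\end{enumerate}
The radii are chosen in order. The data on the cores of $j$-simplices are fixed before $r_j$, which may then be taken as small as we like.
\end{lemma}

\startproof
Choose a smooth function $\varrho(s)$ which equals $cr+s-r$ on the collar and $cs$ near $2r$, with $c/2\le\varrho'\le1$ and $c/2\le\varrho(s)/s\le2c$. We start with
\[
h_\emptyset=c\gamma,\qquad h_\sigma(y)=\varrho(|y|)\,\omega_\sigma(y).
\]
We also carry a parameter $\zeta$. Initially $\zeta(p)=p$ at level $\emptyset$, and $\zeta=b_\sigma$ at level $\sigma$.

For $j=0,\ldots,n-1$ we modify these maps near the $j$-simplices. Outside the holes already made, the maps stay smooth on each simplex. We maintain the following property.

\medskip\noindent
$(*)$ At a point $x$ of an untreated simplex $\tau$, write the derivative of $h$ on $C_\tau$ as $T_x+K_x$, with $T_x$ tangent and $K_x$ normal to $h(\tau)$. Then $\zeta(x)\in\tau$ and $K_x\approx cW_xP^\tau_{\zeta(x)}$. Here $W_x$ is a smooth field of linear maps, normal to $h(\tau)$, with singular values bounded above and below.

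\medskip
To treat $\tau$, we deform $T_x+K_x$ through homogeneous maps, in five stages.
\begin{enumerate}
\item Move $K_x$ linearly to $cW_xP^\tau_{\zeta(x)}$.
\item Scale $T_x$ to zero.
\item Move $W_x$ linearly to the isometric factor $N_x$ of its polar decomposition.
\item Move $\zeta$ linearly to $b_\tau$.
\item Rescale each ray, ending at the map $c|y|N_x\omega_\tau(y)$.
\end{enumerate}
Parametrize this path smoothly as $K_{x,s}$, for $0\le s\le1$. Choose $\ell$ so large that a function $s(|y|)$ can pass from $0$ near $\ell r$ to $1$ near $2r$ with $|s'|\le\epsilon/|y|$. Then take $r$ so small that all earlier data are nearly constant at the scale $\ell r$. Define the new map by
\[
h(x,y)=\begin{cases}h(x)+K_{x,s(|y|)}(y),&2r\le|y|\le\ell r,\\ h(x)+\varrho(|y|)N_x\omega_\tau(y),&r-w\le|y|\le2r.\end{cases}
\]
Join it to the old map by a cutoff on $\ell r\le|y|\le2\ell r$, and set $N^\sigma_\tau=N_x$. The new value of $\zeta$ is the one used in $K_{x,s}$, and it is $b_\tau$ on the shell. If $\tau$ has codimension one we make no hole, and use $h(x)+c|y|N_x\omega_\tau(y)$ for all $|y|\le2r$. This map is smooth across $\tau$.

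Between $2r$ and $\ell r$ the new derivative is $\approx(dh|_\tau,dK_{x,s})$. For $\rho>\tau$, the derivative of $P^\tau_\zeta$ along $\rho$, modulo the directions tangent to $\rho$, is a linear image of $P^\rho_\zeta$. Modulo those directions, $T_x$ contributes nothing and rescaling rays contributes a scalar. So $(*)$ persists.

In the shell of any simplex, the image of its radial direction has length $\varrho'\in[c/2,1]$, and it is orthogonal to the images of the perpendicular directions. The five stages at a later simplex preserve this up to $\approx$. Indeed, they leave the tangential derivative alone, scale $T_x$, and change $K_x$ within the normal space. On the directions perpendicular to all the relevant radial ones, $dh/c$ stays near a compact set of nonsingular maps. This set is independent of $c$ and $\epsilon$, because there are only $n$ rounds and each uses a compact family of paths. Taking $c$ small gives (H1).

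Just after $\tau$ is treated, $h_\sigma(x,y)=h_\sigma(x)+N_xh_\tau(y)$ on its shell, and $\zeta$ agrees at the two levels. Later rounds use the same cutoffs at both levels. The five stages depend continuously on their input and commute with isometries and with adding an orthogonal factor. This gives (H2). Later rounds move points by $o(r_\sigma)$ and change $dh_\sigma(\partial_r)$ by $\approx0$. This gives (H3).
\finishproof

\section{The Lifting Property}
\label{sec:lift}

We lift the flattened cores by corrugation, as in [{\bf Ku}]. We need the result to be a graph, and we need the same corrugations to occur at every level.

\subsection{Decomposing the Defect}

Let $D_\tau(v)=|v|^2-|dh_\emptyset(v)|^2$ on the core $\tau$. A {\it wave\/} on $\tau$ is a pair $(\alpha,\phi)$ of smooth functions, with $\alpha\ge0$ and with $\phi$ defined and nonsingular near the support of $\alpha$. Its {\it form\/} is $\alpha^2d\phi^2$. We extend a wave to the higher cores as $(\chi(|y|)\alpha(x),\phi(x))$. Here the cutoff $\chi$ is $1$ for $|y|\le r+6w$ and $0$ near $2r$.

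\begin{lemma}
\label{waves}
We can choose finitely many waves on each core $\tau$ so that:
\begin{enumerate}
\item On $\tau$, the forms of the waves of $\tau$ and of its faces add up to $\approx D_\tau$.
\item In the collar of a face $\sigma<\tau$, each wave of $\tau$ depends only on the coordinate in $C_\sigma$, and satisfies $\alpha\,d\phi(\partial_r)\approx0$.
\item At most $(n+1)^3$ waves of $\tau$ are nonzero at any point.
\end{enumerate}
\end{lemma}

\startproof
We go up in dimension. We choose $r_j$ after the waves of the $j$-simplices, so small that the earlier amplitudes and forms are nearly constant at the scale $r_j$. Let $\Sigma$ be the sum of the forms chosen so far. We maintain that $\Sigma\le D_\rho$, up to $\approx$, on each higher core $\rho$. Initially this is (H1).

So the remainder $D_\tau-\Sigma$ is $\approx$ a nonnegative form. Consider it in the collar of a face $\sigma$. The waves of $\sigma$ and its faces contribute $D_\sigma$, and the other waves depend only on $y\in C_\sigma$. By (H2), the remainder is $\approx$ the pullback of a form on $C_\sigma$. By (H3) it is $\approx0$ on $\partial_r$.

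We cover $\tau$ as follows. Take its faces $\sigma$ in order of decreasing dimension. Cover the part of the collar of $\sigma$ not yet covered by sets $\{y\in O\}$. Here the sets $O\subset C_\sigma$ are small, have multiplicity at most $n+1$, and avoid the closed collars of the higher faces. Finally, cover what remains by small sets which avoid all collars. On each set the remainder is $\approx\sum d\phi_i^2$ for at most $n$ linear functions $\phi_i$. On $\{y\in O\}$ we take these to be functions of $y$.

Choose a bump function $\beta$ for each set, a function of $y$ on $\{y\in O\}$, and put $\alpha=\beta/(\sum\beta^2)^{1/2}$. Every set meeting the collar of $\sigma$ comes from $\sigma$ or from a higher face. So on that collar all these functions depend only on $y\in C_\sigma$. The pairs $(\alpha,\phi_i)$ have the three properties.

On a higher core $\rho$ the new sum is $\approx(1-\chi^2)\Sigma+\chi^2D_\tau$. By (H2), $D_\rho$ splits in the shell of $\tau$ as $D_\tau$ plus a nonnegative form, up to $\approx$. So the inequality persists.
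\finishproof

By (H2), the waves of the simplices above $\sigma$ descend to the collar in $C_\sigma$, and they decompose the defect of $h_\sigma$ in the same way. From now on, level $\sigma$ means this collar.

\subsection{Corrugating a Graph}

Let $F$ be a linear injection onto a hyperplane of $N^\perp$, where $N$ is one of our normal frames. Suppose that its oriented unit normal $\nu\in N^\perp$ satisfies $\ip{\nu}{e}>0$. Let $\theta$ be a nonzero covector. Choose $v$ so that $Fv$ is a unit vector perpendicular to $F(\ker\theta)$ and $\theta(v)>0$.

In the plane spanned by $Fv$ and $\nu$, take orthonormal coordinates whose second axis is the projection of $e$. The line through $Fv$ is a graph $Y=\beta X$. Replace it by the graph $Y=\beta X+A\sin2\pi X$, where $A\ge0$ is the unique value which multiplies length by $\sqrt{1+\theta(v)^2}$. Traverse one period at constant speed in unit time, and rescale the velocity $V(s)$ so that its mean is $Fv$. Put
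\[
F_s=F+(V(s)-Fv)\otimes\theta/\theta(v).
\]
Then $F_s=F$ on $\ker\theta$, and the metric induced by $F_s$ is that of $F$ plus $\theta^2$. The new normal again has positive vertical component, because the curve is a graph. Also, $F_s$ is continuous in all the data, and tends to $F$ as $\theta\to0$.

Given a smooth map $G$ and a wave $(\alpha,\phi)$, take $F=dG$ and $\theta=\alpha\,d\phi$, and set
\[
G'=G+\frac1\lambda\int_0^{\lambda\phi}\frac{V(s)-Fv}{d\phi(v)}\,ds .
\]
We first smooth the integrand slightly, keeping its mean zero. For a large frequency $\lambda$, the map $G'$ is as close as we like to $G$, and $dG'$ is as close as we like to $F_{\lambda\phi}$.

Order the waves by the dimension of their cores, and give them rapidly increasing frequencies. We use the same frequencies at every level. At level $\sigma$, corrugate $h_\sigma$ on the core $\tau$ by the waves of all $\tau'$ with $\sigma<\tau'\le\tau$. Call the result $G^\sigma_\tau$. Let $\nu^\sigma_\tau$ be its unit normal perpendicular to $N^\sigma_\tau$, and define the linear map
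\[
R^\sigma_\tau=(dG^\sigma_\tau,\ N^\sigma_\tau,\ \nu^\sigma_\tau)\quad\text{on}\quad T\tau\times\R^m\times\R .
\]

\begin{lemma}
\label{lift}
There is $\kappa>0$ such that:
\begin{enumerate}
\item[\rm(G1)] $R^\sigma_\tau$ is $\approx$ an orientation-preserving isometry, and $\ip{\nu^\sigma_\tau}{e}\ge\kappa$.
\item[\rm(G2)] If $\sigma<\tau<\rho$, then $R^\sigma_\rho\approx R^\sigma_\tau\circ(\id\times R^\tau_\rho)$ in the collar of $\tau$.
\item[\rm(G3)] $dG^\sigma_\tau(\partial_r)\approx\omega_\sigma$ for $\sigma\ne\emptyset$.
\item[\rm(G4)] The maps $G$ are as close as we like to the maps $h$. At level $\tau\ne\emptyset$, this closeness can be prescribed after all the maps $G^\sigma_\tau$ are fixed.
\end{enumerate}
\end{lemma}

\startproof
At each point at most $(n+1)^4$ waves act, and their covectors are bounded. So $dG$ is obtained from $dh$ by a bounded number of continuous operations, each of which keeps $\ip{\nu}{e}$ positive. By (H1) and compactness, $\ip{\nu}{e}$ has a lower bound independent of $\epsilon$. For the same reason, the operations respect $\approx$. Now (G1) follows from Lemma~\ref{waves}(1), and (G3) follows from (H3) and Lemma~\ref{waves}(2).

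For (G2), work at a point $(x,y)$ of $\rho$. The waves of $\tau$ and its faces act first. Their phases depend only on $x$, and their amplitudes are $\approx$ those at $x$. So by (H2), after they act, the derivative is $\approx R^\sigma_\tau\circ(\id\times dh_\tau)$. The remaining waves depend only on $y$, and they are the ones used at level $\tau$. Since $N^\sigma_\tau$ is $\approx$ horizontal,
\begin{equation}
\label{vertical}
\ip{R^\sigma_\tau v}{e}\approx\ip{v}{e}\,\ip{\nu^\sigma_\tau}{e}\qquad\text{for unit }v\in\R^m\times\R .
\end{equation}
Hence $R^\sigma_\tau$ matches the vertical axes in the planes of corrugation at the two levels, and each remaining operation commutes with it up to $\approx$.

Finally, the frequencies used at level $\tau$ are chosen after those used for $G^\sigma_\tau$. This gives (G4).
\finishproof

\section{Realization}
\label{sec:real}

We choose $\epsilon$ small, then the radii, waves and frequencies, then $t\ll\epsilon$, and last the scale $a$. We first build thin maps, then foldings which follow them, and then fill in the holes. Each construction runs through the levels in order of decreasing dimension of $\sigma$, ending with $\emptyset$.

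We use the Nash--Kuiper theorem in the following form [{\bf Ku}], [{\bf D}].

\begin{theorem}
\label{NK}
Let $q$ be a continuous Riemannian metric on a compact $m$-manifold, possibly with boundary. Let $f$ be a $C^1$ immersion into $\R^{m+1}$ with $(1-\eta)q\le|df|^2<q$, where $\eta<1/2$. Then there are isometric $C^1$ immersions $f'$, arbitrarily $C^0$-close to $f$, with $|df'-df|_q\le C_m\sqrt\eta$.
\end{theorem}

The last bound is the sum of the derivative estimates for the stages of the proof. Its constant depends only on the number of primitive metrics used at one point, and this can be bounded in terms of $m$. The theorem applies to $C^1$ manifolds, since these have compatible smooth structures.

\subsection{The Thin Maps}
\label{sec:thinmaps}

Each level $\sigma$ will produce a $C^1$ manifold $B_\sigma$ and an immersion $f^\sigma$ of it. When $\sigma\ne\emptyset$ has codimension $m$, it will also produce a {\it model\/} $(Y_\sigma,\xi_\sigma,\psi_\sigma)$. Write the points of $\R^m\times\R$ as $(z,s)$.
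\begin{itemize}
\item $Y_\sigma$ is a $C^1$ graph over the ball $|z|<cr+4w$. For $|z|\ge cr$ it is the image of $f^\sigma$. Its slope is bounded independently of $\epsilon$, and its height is as small as we like in the sense of (G4).
\item $\psi_\sigma$ is a smooth function of $|z|$. It is $0$ for $|z|\le cr+w$, increases to $1-\epsilon$ at $cr+2w$, and is constant afterwards.
\item $\xi_\sigma$ is a continuous unit vector field along $Y_\sigma$, equal to $e$ for $|z|\le cr+2w$.
\end{itemize}
The {\it ring\/} of $Y_\sigma$ is the part where $|z|>cr+3w$. For the bulk we put $Y=\{0\}\subset\R$, with $\xi=e$ and $\psi=1-\epsilon$.

For each core $\tau>\sigma$, level $\sigma$ will further produce a $C^1$ map $f^\sigma_\tau$ on an open subset of the flat manifold $\tau\times\R^{m_\tau}\times\R$, where $m_\tau$ is the codimension of $\tau$. This map extends $f^\sigma$ and is thin along $\xi_\tau$, with a constant independent of $t$. Along $\tau\times Y_\tau$ it satisfies
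\begin{equation}
\label{jet}
df^\sigma_\tau\approx R^\sigma_\tau S_\tau,\qquad S_\tau=\operatorname{diag}(1,\ldots,1,\psi_\tau).
\end{equation}
Assume all this has been done above $\sigma$.

\paragraph{The Manifold:}
Start with the bulk, and take the simplices $\tau>\sigma$ in order of decreasing dimension. Over the collar of $\tau$, the manifold built so far is $\tau\times B_\tau$. Using $\id\times f^\tau$, delete the part where $|z|\le cr+3w$, and glue in $\tau\times Y_\tau$ along its ring. The result is $B_\sigma$. What remains of $\tau\times Y_\tau$ after the later deletions is the {\it chart of $\tau$}. Two charts $\tau<\rho$ overlap in the ring of $\tau$, and the transition map is $\id\times f^\tau_\rho$.

\paragraph{The Metric:}
Along the chart of $\rho$, consider the ambient quadratic form
\[
q^0_\rho(v)=(1-t)\bigl(|v|^2-\ip{v}{\xi_\rho}^2\bigr)+\psi_\rho^2\ip{v}{\xi_\rho}^2 .
\]
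Its defect satisfies (\ref{thin}). Also $q^0_\rho(v)\approx|S_\rho v|^2$, because at each point either $\xi_\rho=e$ or $\psi_\rho\approx1$.

We define forms $q_\rho$ in order of increasing dimension. On the overlap with a chart $\tau<\rho$, let $q_\rho$ be the pullback of $q_\tau$ by $\id\times f^\tau_\rho$. Different choices of $\tau$ give the same form, by (\ref{cocycle}) below at the higher levels. The defect of this form satisfies (\ref{thin}), by Lemma~\ref{compose} and the definition of $\xi_\tau$ below. The form is $\approx q_\rho^0$, by (\ref{jet}) and because $q_\tau(v)\approx|v|^2$ on the ring. It vanishes on $e$ where $|z|\le cr+w$.

Extend it over the chart by a partition of unity with $q^0_\rho$. All three properties survive. The forms $q_\rho$ restrict to one continuous Riemannian metric $q$ on $B_\sigma$. By the slope bounds, $q$ is comparable in each chart to the Euclidean metric, independently of $\epsilon$.

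\paragraph{The Immersion:}
On the chart of $\tau$ define
\[
\Phi_\tau(x,z,s)=G^\sigma_\tau(x)+N^\sigma_\tau(x)\,z+\psi_\tau(z)\,s\,\nu^\sigma_\tau(x).
\]
Then $d\Phi_\tau\approx R^\sigma_\tau S_\tau$. Indeed, the term containing $dN$ is small because $r_\tau$ was chosen after $N$. The terms containing $d\nu$ and $d\psi$ are small because the height of $Y_\tau$ is prescribed after $\nu$ and $\psi$.

On the overlap of charts $\tau<\rho$, the derivatives of $\Phi_\tau$ and $\Phi_\rho$ agree up to $\approx$, by (G2) and by (\ref{jet}) at level $\tau$. Their values agree up to $o(r_\tau)$, by (H2). Patch these maps in the order in which the charts were glued, using in the ring of $\tau$ a cutoff with derivative $O(1/r_\tau)$. We obtain a $C^1$ map of $B_\sigma$ whose derivative is $\approx R^\sigma_\tau S_\tau$ in each chart. Its induced metric is therefore $\approx q$.

Scale this map by a factor $\approx1$ to make it strictly short, and apply Theorem~\ref{NK}. This gives an isometric $C^1$ immersion $f^\sigma$ of $(B_\sigma,q)$, with the same derivative up to $\approx$.

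\paragraph{The Ambient Maps:}
Write $q_\tau(v)=|Sv|^2$, with $S$ symmetric and nonnegative. At each point of the chart there is a unique orientation-preserving isometry $R$ such that $RS$ extends $df^\sigma$. It is continuous, and $R\approx R^\sigma_\tau$. By Whitney's extension theorem, $f^\sigma$ extends to a $C^1$ map $f^\sigma_\tau$ with derivative $RS$ along the chart. This map satisfies (\ref{jet}), and it is thin on a small neighborhood of the chart.

Where $|z|\le cr+w/2$, we take $f^\sigma_\tau$ to be constant on vertical lines, and we include these whole lines in its domain. By the uniqueness of $R$, the two sides of
\begin{equation}
\label{cocycle}
f^\sigma_\rho=f^\sigma_\tau\circ(\id\times f^\tau_\rho)
\end{equation}
have the same values and derivatives along the overlap of the charts. Making the extensions in order of increasing dimension, with a partition of unity, we arrange that (\ref{cocycle}) holds near the overlaps.

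\paragraph{The Model:}
Let $\sigma\ne\emptyset$. By (\ref{vertical}), (\ref{jet}) and the slope bounds for the $Y_\tau$, the normal of $f^\sigma$ has vertical component bounded below independently of $\epsilon$. So the horizontal part of $f^\sigma$ is an orientation-preserving local diffeomorphism.

The manifold $B_\sigma$ comes from the collar by replacing balls in the cones $C_\tau$ with the balls $Y_\tau$. It thus receives a degree one map from the collar. Followed by $f^\sigma$, this map is within $o(r)$ of the homeomorphism in (H3). Hence each point of the annulus $cr-w/2\le|z|\le cr+4w$ is covered exactly once, and the image of $f^\sigma$ is a graph there. Its height is as small as we like, since $h_\sigma$ and the frames $N$ are horizontal. We cut the height off to zero inside $|z|=cr$ to get $Y_\sigma$.

Let $\xi'$ be the unit normal to $df^\sigma_\tau(\xi_\tau^\perp)$ which is $\approx R^\sigma_\tau\xi_\tau$. By (\ref{cocycle}), it does not depend on the chart. Let $\xi_\sigma$ be the normalization of
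\begin{equation}
\label{rotate}
(1-\mu)e+\mu\xi',
\end{equation}
where $\mu(|z|)$ rises from $0$ at $cr+2w$ to $1$ at $cr+3w$. By (\ref{vertical}) and induction, $\ip{\xi'}{e}$ and $\ip{\xi_\sigma}{e}$ are bounded below independently of $\epsilon$. On the ring we have $\xi_\sigma=\xi'$, as Lemma~\ref{compose} requires. This completes level $\sigma$.

\subsection{The Origami Maps}

We now build foldings $\Psi^\sigma_\tau$ which follow the maps $f^\sigma_\tau$ at a common scale $a$, with constants independent of $t$. They will satisfy
\begin{equation}
\label{exact}
\Psi^\sigma_\rho=\Psi^\sigma_\tau\circ(\id\times\Psi^\tau_\rho)
\end{equation}
near the overlaps. At level $\sigma$, take the cores $\rho$ in order of increasing dimension. The right side of (\ref{exact}) is already defined. Different choices of $\tau$ agree, by earlier cases of (\ref{exact}). By Lemma~\ref{compose} and (\ref{cocycle}), this folding follows $f^\sigma_\rho$. Proposition~\ref{engine} extends it over the chart, including a long segment of each of the vertical lines above.

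For unit vectors $\nn$ and $\xi$, put
\[
\nn^\xi=2\ip{\nn}{\xi}\xi-\nn .
\]
If a parametrized hyperplane has oriented normal $\nn$, then its mirror image in $\xi^\perp$ has oriented normal $\nn^\xi$.

\begin{lemma}
\label{induct}
There is $\kappa>0$ such that the following holds when $\epsilon$, then $t$, then $a$ are small.
\begin{enumerate}
\item Each level $\sigma$ has an origami map $F_\sigma$ whose image lies within $O(a)$ of the image of $f^\sigma$. The oriented normal of each piece satisfies
\[
\ip{\nn}{e}\ge\kappa,\qquad\ip{\nn^{\xi'}}{e}\ge\kappa .
\]
\item For $\sigma\ne\emptyset$, there is an origami map $E_\sigma$ of the ball $|y|\le r+5w$ in $C_\sigma$. It equals $F_\sigma$ for $|y|\ge r+w/4$, and it maps the rest of the ball into $\{|z|<cr+w/2\}$. Its pieces satisfy
\[
\ip{\nn}{e}\ge\kappa,\qquad\ip{\nn^{\xi_\sigma}}{e}\ge\kappa .
\]
\end{enumerate}
\end{lemma}

Here the fields are extended continuously off their hypersurfaces, with $\xi_\sigma=e$ on the whole cylinder $|z|\le cr+2w$. We define $\xi'$ at level $\emptyset$ as at the other levels.

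\startproof
We allow $\kappa$ to decrease from one level to the next. For the bulk, $E$ sends a point to $0\in\R$.

\medskip\noindent{\it The map $F_\sigma$.}
Define
\[
F_\sigma(x,y)=\Psi^\sigma_\tau(x,E_\tau(y))
\]
whenever $(x,E_\tau(y))$ lies in the domain of $\Psi^\sigma_\tau$. For small $a$ these formulas cover the whole level, since $E_\tau(y)$ lies near $Y_\tau$ or in the cylinder $|z|<cr+w/2$. Over the ring of $\tau$ we have $E_\tau=F_\tau=\Psi^\tau_\rho\circ(\id\times E_\rho)$. So the formulas agree, by (\ref{exact}). Thus $F_\sigma$ is an origami map, and (F1) gives the claim about its image.

A piece of $\id\times E_\tau$ has a normal $\nn_0\in\R^{m_\tau}\times\R$. Write $R=R^\sigma_\tau$. By (F2) and (\ref{jet}), the derivative of $\Psi^\sigma_\tau$ is $\approx R$, or $\approx R$ composed with reflection in $\xi_\tau^\perp$. The error from (F2) is $O(\sqrt t)$, with a constant independent of $t$, so we can make it less than $\epsilon$. Hence
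\[
\{\nn,\ \nn^{\xi'}\}\approx\{R\nn_0,\ R\nn_0^{\xi_\tau}\}.
\]
Part 2 for $\tau$, together with (\ref{vertical}) and (G1), now gives Part 1.

\medskip\noindent{\it Turning the mirror.}
Let $\nn$ be the normal of a piece of $F_\sigma$. Consider the quadratic form
\[
H(\xi)=2\ip{\nn}{\xi}\ip{\xi}{e}-\ip{\nn}{e}|\xi|^2 .
\]
For unit $\xi$ it equals $\ip{\nn^\xi}{e}$. By Part 1, $H(e)\ge\kappa$ and $H(\xi')\ge\kappa$. Adding these gives $\ip{\nn}{\xi'}\ip{\xi'}{e}\ge\kappa$. Since $0<\ip{\xi'}{e}\le1$, the associated bilinear form satisfies $H(e,\xi')=\ip{\nn}{\xi'}\ge\kappa$. So $H\ge\kappa$ on the segment (\ref{rotate}). The vectors on that segment have length at most $1$, and therefore $\ip{\nn^{\xi_\sigma}}{e}\ge\kappa$.

\medskip\noindent{\it Filling the hole.}
Write $\omega=\omega_\sigma(y)$. On every piece of $F_\sigma$,
\[
F_\sigma(y)=(cr+|y|-r)\,\omega+o(r),\qquad dF_\sigma(\partial_r)\approx\omega .
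\]
The first formula comes from (H3). For the second, note that in the chart of $\tau$ the vector $\partial_r$ is $\approx$ tangent to $\tau$, since $r_\tau\ll r_\sigma$. Vectors tangent to $\tau$ are fixed by $\id\times E_\tau$ and are perpendicular to $\xi_\tau$. So (G3) applies.

Put $b=-r\sqrt{1-c^2}\,e$ and $p(y)=|F_\sigma(y)-b|^2-|y|^2$. Then
\[
p=-2(1-c)\,r\,(|y|-r)+o(r^2),\qquad \partial_rp=-2(1-c)\,r+o(r).
\]
So each ray of $C_\sigma$ meets the set $\Gamma=\{p=0\}$ exactly once, at distance $r+o(r)$ from the apex.

Subdivide so that each piece lies in one simplicial cone of $C_\sigma$. On a piece, $F_\sigma$ is the restriction of an affine isometric embedding $J$ of that cone, and
\[
p(y)=|J(y)-b|^2-|J(y)-J(0)|^2 .
\]
Thus $\Gamma$ is polyhedral, and $J$ maps its part of $\Gamma$ into the bisector of $b$ and $J(0)$. On the cone from the apex over that part, let $E_\sigma$ be $J$ followed by reflection in the bisector. This sends the apex to $b$, and sends each segment from the apex to $\Gamma$ affinely onto the corresponding segment from $b$. So the definitions agree on common faces. Outside $\Gamma$, put $E_\sigma=F_\sigma$. We get an origami map, and by convexity the new pieces lie in $\{|z|<cr+w/2\}$.

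It remains to bound the normals of the new pieces. We have $J(0)=(c-1)r\omega+o(r)$. So, up to $\approx$, the reflection sends $\omega$ to $c\,\omega+\sqrt{1-c^2}\,e$, and it changes the horizontal part of any vector by a multiple of $\omega$. Now $\ip{\nn}{e}$ is the determinant of the horizontal part of the derivative. Compute it in an orthonormal basis starting with $\partial_r$. The reflection changes the first column from $\omega$ to $c\,\omega$, and changes the others by multiples of $\omega$. So it multiplies $\ip{\nn}{e}$ by $\approx c$. Since $\xi_\sigma=e$ here, we have $\ip{\nn^{\xi_\sigma}}{e}=\ip{\nn}{e}$. This proves Part 2.
\finishproof

\subsection{Completing the Proof}

Let $F=F_\emptyset:M\to\R^{n+1}$. This is an origami map, and $F\approx c\gamma$ by (H3) and the construction. For small $\epsilon$, its image lies in a tubular neighborhood of $cB$. Let $\pi$ be the normal projection to $cB$.

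At $F(p)$, the fiber of $\pi$ has direction $\approx e$. By Lemma~\ref{induct}, each piece of $F$ has $\ip{\nn}{e}\ge\kappa$, where $\kappa$ does not depend on $\epsilon$. So $\pi\circ F$ has positive Jacobian on every closed piece. Its fibers are therefore finite, and it has positive local degree at every point.

On the other hand, $\pi\circ F$ is close to the homeomorphism $c\gamma$, so it has degree one on each component. Hence each fiber is a single point. Thus $\pi\circ F$ is a homeomorphism, and $F$ is an embedding whose image is a normal graph over $cB$. This proves the Realization Theorem.

\begin{remark}
The proof gives no useful bound on the number of pieces. It also uses that each normal cone flattens homeomorphically into a horizontal space, so it does not apply to polyhedra which are not PL manifolds.
\end{remark}

\section{References}

\setlength{\parskip}{0.6\baselineskip}
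\setlength{\parindent}{0pt}

[{\bf A}] A. V. Akopyan, {\it PL-analogue of Nash--Kuiper theorem}, preprint (2007)

[{\bf Br}] U. Brehm, {\it Extensions of distance reducing mappings to piecewise congruent mappings on $\R^m$}, J. Geom. {\bf 16} (1981) pp 187--193

[{\bf BZ1}] Y. D. Burago and V. A. Zalgaller, {\it Polyhedral realizations of developments\/} (in Russian), Vestnik Leningrad Univ. {\bf 15} (1960) pp 66--80

[{\bf BZ2}] Y. D. Burago and V. A. Zalgaller, {\it Isometric piecewise-linear embeddings of two-dimensional manifolds with a polyhedral metric into $\R^3$}, Algebra i Analiz {\bf 7}(3) (1995) pp 76--95

[{\bf D}] C. De Lellis, {\it The masterpieces of John Forbes Nash Jr.}, in The Abel Prize 2013--2017, Springer (2019)

[{\bf DLST}] P. G. Doyle, F. Lander, R. E. Schwartz and S. Trettel, {\it A Universal $8$-Vertex Origami Torus Triangulation}, arXiv:2611.21909 (2026)

[{\bf DS}] P. G. Doyle and R. E. Schwartz, {\it Collapsibility and Near Universality for Vertex Minimal Paper Tori}, arXiv:2510.12623 (2025)

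[{\bf G}] M. Gromov, {\it Partial Differential Relations}, Springer (1986)

[{\bf H}] M. W. Hirsch, {\it On combinatorial submanifolds of differentiable manifolds}, Comment. Math. Helv. {\bf 36} (1961) pp 103--111

[{\bf Kr}] S. Krat, {\it Approximation Problems in Length Geometry}, Ph.D. thesis, Pennsylvania State University (2004)

[{\bf Ku}] N. H. Kuiper, {\it On $C^1$-isometric imbeddings I, II}, Indag. Math. {\bf 17} (1955) pp 545--556, 683--689

[{\bf L}] F. Lander, {\it The Two Most Symmetric Flat Tori as Eight-Vertex Paper Tori}, arXiv:2609.10703 (2026)

[{\bf LT}] F. Lazarus and F. Tallerie, {\it A Universal Triangulation for Flat Tori}, Discrete Comput. Geom. {\bf 71} (2024) pp 278--307

[{\bf Mi}] B. Minemyer, {\it Isometric Embeddings of Polyhedra into Euclidean Space}, arXiv:1211.0586 (2012)

[{\bf Mu}] J. R. Munkres, {\it Elementary Differential Topology}, Annals of Mathematics Studies {\bf 54}, Princeton (1966)

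[{\bf N}] J. Nash, {\it $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60} (1954) pp 383--396

[{\bf PY}] A. Petrunin and A. Yashinski, {\it Piecewise distance preserving maps}, St. Petersburg Math. J. {\bf 27} (2016) pp 155--175

[{\bf Sa}] E. Saucan, {\it On a construction of Burago and Zalgaller}, Asian J. Math. {\bf 16} (2012) pp 587--606

[{\bf Z}] V. A. Zalgaller, {\it Isometric imbedding of polyhedra\/} (in Russian), Dokl. Akad. Nauk SSSR {\bf 123} (1958) pp 599--601

\end{document}
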